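\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\err}{err}
\newcommand{\G}{\mathfrak G}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}

\begin{document}

\title[Quantum round complexity is not computable]{The round complexity of distributed quantum algorithms is not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every fixed $T\geq 1$, it is undecidable whether a locally checkable problem without inputs on regular trees can be solved in $T$ rounds of the quantum LOCAL model. The question is $\Pi^0_2$-complete, whereas its classical counterpart is decidable. It follows that Brandt's round elimination theorem has no quantum analogue: no computable transformation of problems lowers the quantum round complexity by exactly one. The proof converts an arbitrary nonlocal game into a problem without inputs and then applies MIP*=RE and its refinements.
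\end{abstract}

\maketitle

\section{Introduction}

By a \textbf{problem} we mean a locally checkable labeling problem without inputs on trees of maximum degree $\Delta$. It is specified by listing the configurations of labels allowed around a vertex of degree $\Delta$ and across an edge. We prove the following.

\begin{thm*}
Fix $T\geq 1$. No algorithm decides whether a given problem can be solved in $T$ rounds of the quantum LOCAL model. The set of problems that can be so solved is $\Pi^0_2$-complete.
\end{thm*}

The definitions are in Section 2. Informally, every vertex of the tree is a quantum computer, neighbors exchange quantum messages of unrestricted size for $T$ rounds, and each vertex then writes down its part of the solution. The degree can be fixed as well: the theorem holds for $T=1$ and any sufficiently large $\Delta$, and for $\Delta=3$ and any sufficiently large $T$.

Classically, Naor and Stockmeyer \cite{NS} showed that solvability in a \emph{given} number of rounds is decidable. (Their undecidability theorem concerns solvability in \emph{some} constant number of rounds, on grids.) On trees much more is true. Extending arguments from \cite{Li,LLL}, Brandt \cite{Br} constructed a computable map $\Pi\mapsto\Pi'$ such that, for deterministic anonymous algorithms and all $T\geq1$, the problem $\Pi$ is solvable in $T$ rounds if and only if $\Pi'$ is solvable in $T-1$ rounds. This \textbf{round elimination} theorem underlies many of the known lower bounds in the subject, including those for maximal matchings and maximal independent sets in \cite{MM}.

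A basic question about the quantum model is whether it has a comparable tool. The standard quantum lower bounds use only causality and the independence of distant vertices \cite{GKM,AF,CR}. Balliu et al.\ \cite{GHZ} found a problem that takes one quantum round although round elimination gives it a classical lower bound of $\Omega(\Delta)$. Thus Brandt's particular map does not work for quantum algorithms. Their example leaves open whether a different map does, and our main theorem answers this.

\begin{thm*}
There is no computable map $\Pi\mapsto\Pi'$ such that, for all $T\geq1$, the problem $\Pi$ is solvable in $T$ quantum rounds if and only if $\Pi'$ is solvable in $T-1$ quantum rounds.
\end{thm*}

The main theorem is proved in Section 3 by a reduction from nonlocal games, using MIP*=RE \cite{MIP} and its refinements \cite{MNY,NZ}. Games have been turned into distributed problems before; the closest work is \cite{AF,GHZ}. Our reduction has to be sound against \emph{quantum} algorithms, in a setting with no inputs. The algorithm therefore generates the questions itself, and could try to correlate them with the entangled state or to avoid the hard ones. We use the symmetry of the tree to force every question to occur. We also arrange that each player's question can be reconstructed from outputs that are too far away to be correlated with the other player. The idea of replacing a free choice by agreement with an independent observer is due to Fritz \cite{Fr}.

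Section 4 concerns the size of messages. On a bounded-degree tree with $n$ vertices, a classical algorithm with a fixed number of rounds needs only messages of $O(\log n)$ bits. We show that no quantum statement of this kind holds.

\begin{thm*}
For every computable function $f$, there is a problem that is solvable in one quantum round, but only by algorithms that send messages of more than $f(n)$ qubits for infinitely many $n$.
\end{thm*}

In Section 5, we prove the theorem on round elimination and show that every effective method for proving quantum lower bounds misses infinitely many true ones. In Section 6, we turn to problems with inputs on paths and prove that their quantum round complexity cannot be approximated within any factor less than $2$.

These results concern the number of rounds and not its order of growth. The problems constructed in Section 3 can be solved classically in $T+1$ rounds. We do not rule out a lossy form of round elimination that still proves good asymptotic bounds.

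\section{A little distributed computing}

\begin{defn}
A \textbf{problem} $\Pi$ consists of an integer $\Delta\geq3$, a finite set $\Sigma$ of labels, a collection of allowed multisets of $\Delta$ labels, and a collection of allowed multisets of two labels. A \textbf{solution} on a tree of maximum degree at most $\Delta$ assigns a label to each ordered pair $(w,w')$ of adjacent vertices, so that:
\begin{itemize}
\item if $w$ has degree $\Delta$, the labels of the pairs $(w,w')$ form an allowed multiset;
\item if $w,w'$ are adjacent and both have degree $\Delta$, the labels of $(w,w')$ and $(w',w)$ form an allowed multiset.
\end{itemize}
\end{defn}

Fix an integer $c\geq1$. An \textbf{instance} of size $n$ is a tree with $n$ vertices and maximum degree at most $\Delta$, together with distinct identifiers from $\{1,\ldots,n^c\}$, a numbering of the edges at each vertex (its \textbf{ports}), and an orientation of the edges. We include the orientation because Brandt's theorem assumes one. Our algorithms will use neither it nor the identifiers.

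In a \textbf{$T$-round algorithm}, each vertex has a finite-dimensional quantum memory, and there is no prior entanglement or shared randomness. In each round, a vertex applies a channel that produces a new memory and one quantum message for each port. The messages are delivered and added to the memories of their recipients. After $T$ rounds, each vertex $w$ performs a measurement whose outcome, its \textbf{output}, labels the pairs $(w,w')$. The operations of a vertex may depend on its identifier, its degree and the orientation at its ports.

\begin{defn}
A problem is \textbf{solvable in $T$ rounds} if, for every $n\geq2$, there is a $T$-round algorithm that fails with probability less than $1/n$ on each instance of size $n$. It is \textbf{exactly solvable in $T$ rounds} if a single $T$-round algorithm, which ignores the identifiers, succeeds with probability $1$ on all instances.
\end{defn}

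The first notion is the usual one, and the second is the quantum counterpart of the model in Brandt's theorem.

By enlarging the memories, we may assume that the initial states are pure, the channels are isometries and the final measurements are projective. This does not change the size of the messages. Just before the measurements, the network is then in a pure state $\Psi\in\bigotimes_w H_w$, where $H_w$ is the final memory of $w$.

\begin{fact}\label{cone}
The reduced state of $\Psi$ on a set $S$ of vertices depends only on the part of the instance within distance $T$ of $S$, including the degrees and ports of those vertices. If $S$ and $S'$ are at distance greater than $2T$, then the reduced state on $S\cup S'$ is the tensor product of the reduced states on $S$ and on $S'$.
\end{fact}

Indeed, only the operations from which a chain of memories and messages leads to $S$ affect the reduced state on $S$. They take place within distance $T$ of $S$, and for $S$ and $S'$ as above they form two disjoint circuits.

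\begin{lem}\label{zero}
A problem is solvable in $0$ rounds if and only if it is exactly solvable in $0$ rounds, and this property is decidable.
\end{lem}

\begin{proof}
A \emph{rule} assigns an output to each of the $2^\Delta$ possible orientations at the ports of a vertex of degree $\Delta$. There are finitely many rules, and one can check whether a rule always yields a solution by inspecting single vertices and edges. It therefore suffices to find a correct rule for a problem that is solvable in $0$ rounds.

Take the algorithm for a large $n$. To each orientation, assign a most likely output under a uniformly random identifier. This output has probability at least $|\Sigma|^{-\Delta}$. Suppose that the resulting rule violates a constraint at some vertex or edge, and place that vertex or edge in a tree of size $n$. Two independent identifiers coincide with probability at most $1/n$. Hence the algorithm fails on some instance with probability at least $|\Sigma|^{-2\Delta}-1/n$, which is impossible for large $n$.
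\end{proof}

\section{Proof of the main theorem}

\begin{defn}
A \textbf{game} $\G$ consists of finite sets $\mathsf Q$ of questions and $\mathsf A$ of answers and a function $V:\mathsf Q^2\times\mathsf A^2\to\{0,1\}$. A \textbf{strategy of dimension $d$} consists of a unit vector $\psi\in\mathbb C^d\otimes\mathbb C^d$ and POVMs $(E^x_a)_a$ and $(F^y_b)_b$ on $\mathbb C^d$, for $x,y\in\mathsf Q$. Its \textbf{error} is
\[
\max_{x,y}\sum_{a,b\,:\,V(x,y,a,b)=0}\langle\psi,(E^x_a\otimes F^y_b)\psi\rangle.
\]
We write $\err_d(\G)$ for the least error in dimension $d$ and put $\err(\G)=\inf_d\err_d(\G)$.
\end{defn}

Games are usually given with a distribution on pairs of questions. After we declare all answers to be winning on the pairs of probability $0$, the condition $\err(\G)=0$ says precisely that the entangled value is $1$. In this notation, the results that we need read as follows.

\begin{fact}\label{games}
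\leavevmode
\begin{enumerate}
\item \cite{MIP} There is a computable map $\M\mapsto\G_\M$ from Turing machines to games such that $\err_d(\G_\M)=0$ for some $d$ if $\M$ halts, and $\err(\G_\M)>0$ otherwise.
\item \cite{MNY} The set of games with $\err(\G)=0$ is $\Pi^0_2$-complete.
\item \cite{NZ} There is a constant $q_0\geq2$ such that \textup{(2)} remains true for games with at most $q_0$ questions.
\end{enumerate}
\end{fact}

We may and do assume that in these games every pair of questions has a winning pair of answers. A game without this property has $\err(\G)=1$ and can be replaced by the CHSH game, which has two questions and positive error.

Fix $\Delta\geq3$ and $T\geq1$, and put $m=(\Delta-1)^T$. Let $\G$ be a game with at most $m+1$ questions. Duplicating questions does not change any $\err_d(\G)$, so we take $\mathsf Q=\{0,\ldots,m\}$.

\begin{defn}
The problem $\Pi(\G)=\Pi(\G,\Delta,T)$ has as labels the tuples
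\[
(s_0,\ldots,s_T;\ r_0,\ldots,r_{T-1};\ a,b),
\]
where $s_j,r_j\in\{0,\ldots,(\Delta-1)^j\}$ and $a,b\in\mathsf A$. We write $s_j(w,w')$, and so on, for the entries of the label of $(w,w')$. The constraints at a vertex $w$ are
\begin{align}
\sum_{w'\sim w}s_0(w,w')&=1,\tag{V1}\label{V1}\\
s_j(w,w')&=\sum_{w''\sim w,\ w''\neq w'}r_{j-1}(w,w'')\qquad(w'\sim w,\ 1\leq j\leq T).\tag{V2}\label{V2}
\end{align}
The constraints on an edge are that, for both orderings $(w,w')$ of its ends,
\begin{gather}
r_j(w,w')=s_j(w',w)\qquad(0\leq j<T),\tag{E1}\label{E1}\\
V\bigl(s_T(w,w'),s_T(w',w),a(w,w'),b(w',w)\bigr)=1.\tag{E2}\label{E2}
\end{gather}
\end{defn}

In words, each vertex points to one of its neighbors. The ends of each edge play $\G$, and the question of a player is the number of vertices at distance $T$ behind it that point in its direction.

\begin{prop}\label{complete}
If $\G$ has a strategy of error $\delta$, then there is a $T$-round algorithm for $\Pi(\G)$ that ignores identifiers and fails with probability at most $2n\delta$ on every instance of size $n$.
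\end{prop}

\begin{proof}
Each vertex sets $s_0=1$ at its first port and $s_0=0$ at the others. In round $j$, the vertex $w$ sends $s_{j-1}(w,w')$ to each neighbor $w'$. It records the numbers that it receives as $r_{j-1}$ and computes $s_j$ by \eqref{V2}. In the first round, it also prepares one copy of $\psi$ for each neighbor, keeps the first half and sends the second.

At the end, $w$ uses the question $s_T(w,w')$ to measure the two halves that it shares with $w'$. The first player's POVM, applied to the half that it kept, gives $a(w,w')$. The second player's POVM, applied to the half that it received, gives $b(w,w')$. Only \eqref{E2} can fail, and each of its fewer than $2n$ occurrences fails with probability at most $\delta$.
\end{proof}

With one more round, the ends of an edge can exchange their questions and output the lexicographically first winning answers. Thus $\Pi(\G)$ has a deterministic solution in $T+1$ rounds.

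For the converse to Proposition \ref{complete} we use a single finite tree $\B$. Take two complete $(\Delta-1)$-ary trees of depth $5T+1$, with roots $u$ and $v$, and join $u$ to $v$. We call the two trees the \textbf{sides} of $\B$. Depths, parents and descendants are taken within a side. Choose a proper $2$-coloring of $\B$ and orient all edges from the first color to the second. Let $N$ be the number of vertices of $\B$.

The \textbf{core} is the set of vertices of depth at most $4T$. By Fact \ref{cone}, the distribution of the outputs on the core is unchanged if further edges are attached to the leaves of $\B$. A labeling is \textbf{good} if it satisfies the constraints at all vertices of the core and on all edges between them.

For a vertex $z\neq u,v$ with parent $z^-$, write $\beta(z)=s_0(z,z^-)$. If $z$ has depth $T$, let $D_z$ be the set of its descendants whose depth lies in $[2T,4T]$.

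\begin{lem}\label{far}
For each vertex $z$ of depth $T$, there is a $\{0,1\}$-valued function $X_z$ of the outputs on $D_z$ such that $X_z=\beta(z)$ for every good labeling. Moreover, every good labeling satisfies
\[
s_T(u,v)=\sum_{z\text{ on the side of }u}X_z,\qquad s_T(v,u)=\sum_{z\text{ on the side of }v}X_z,
\]
where each sum runs over $m$ vertices of depth $T$.
\end{lem}

\begin{proof}
Consider a good labeling. Applying \eqref{E1} and \eqref{V2} alternately gives
\begin{equation}\label{paths}
r_{T-1}(w,w')=\sum s_0(w_T,w_{T-1}),
\end{equation}
where the sum is over all non-backtracking paths $w_0,w_1,\ldots,w_T$ with $w_0=w$ and $w_1=w'$, provided that these paths stay in the core. Together with \eqref{V2} at $u$ and $v$, this gives the two asserted identities with $\beta(z)$ in place of $X_z$.

Now let $z$ have depth in $[T,2T)$ and let $y$ be a child of $z$. Choose $w$ at distance $T$ below $z$, in the subtree rooted at $y$, and apply \eqref{paths} with $w'=w^-$. Each path goes up $i$ steps and then down $T-i$ steps, where $1\leq i\leq T$. The path with $i=T$ contributes $s_0(z,y)$. Every other path ends with a downward step, at a descendant $z'$ of $z$ lying $2(T-i)$ levels below $z$, and contributes $\beta(z')$. All of these paths stay in the core. Let $Z_y$ be the set of such endpoints $z'$, and write $w_y$ for $w$. Then \eqref{V1} at $z$ gives
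\begin{equation}\label{rec}
\beta(z)=1-\sum_{y\text{ child of }z}\Bigl(r_{T-1}(w_y,w_y^-)-\sum_{z'\in Z_y}\beta(z')\Bigr).
\end{equation}

Here $r_{T-1}(w_y,w_y^-)$ is part of the output of $w_y$, whose depth lies in $[2T,3T)$. Each $z'$ is a proper descendant of $z$ of depth less than $4T$. If $z'$ has depth at least $2T$, we read $\beta(z')$ from the output of $z'$. Otherwise we apply \eqref{rec} again. Since the depths increase, this process terminates.

For $z$ of depth $T$, we obtain a fixed expression in the outputs on $D_z$ that equals $\beta(z)$ on every good labeling. Set $X_z=1$ if this expression equals $1$, and $X_z=0$ otherwise.
\end{proof}

Put $C=(2\Delta)^{2m}$. The next proposition is the heart of the proof.

\begin{prop}\label{sound}
Consider a $T$-round algorithm for $\Pi(\G)$ whose messages have at most $k$ qubits, and a set $I$ of identifiers. Suppose that, for every port numbering of $\B$ and every assignment of distinct identifiers from $I$, the output is good with probability at least $1-\eta$. If
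\[
\epsilon:=\eta+\frac{N^2}{|I|}\leq\frac1{4\Delta},
\]
then $\err_d(\G)\leq C\epsilon$, where $d=4^{kT}$.
\end{prop}

\begin{proof}
Let every vertex of $\B$ privately choose a uniformly random identifier from $I$ and a uniformly random numbering of its edges, and then run the algorithm. The operations are local, so this makes sense even when identifiers repeat. The output is good with probability at least $1-\epsilon$.

We regard the random choices as part of the local operations and purify them. We obtain a unit vector $\Psi\in H_A\otimes H_B$, where $H_A$ and $H_B$ are the tensor products of the final memories on the sides of $u$ and $v$. Fact \ref{cone} applies to $\Psi$. Only $2T$ messages cross the edge $uv$, and each multiplies the Schmidt rank by at most $2^k$. Hence $\Psi$ has Schmidt rank at most $d$.

Let $X$ and $Y$ be the sums of the $X_z$ over the sides of $u$ and $v$, respectively.

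\smallskip
\emph{Step 1: every question occurs.} Let $z$ have depth $T$. All vertices within distance $T$ of $z$ have degree $\Delta$. The automorphisms of this ball that fix $z$ preserve the orientation and permute the edges at $z$ transitively. They also preserve the distribution of the identifiers and ports. Hence the $\Delta$ bits $s_0(z,\cdot)$ have the same expectation. Their sum lies in $[0,\Delta]$ and equals $1$ on good labelings, so $|\Pr[\beta(z)=1]-1/\Delta|\leq\epsilon$. By Lemma \ref{far},
\[
\Bigl|\Pr[X_z=1]-\frac1\Delta\Bigr|\leq2\epsilon\leq\frac1{2\Delta}.
\]
As $\Delta\geq3$, the variable $X_z$ takes each of its two values with probability at least $1/(2\Delta)$.

Each $D_z$ is at distance at least $2T+2$ from the union of the others. By Fact \ref{cone}, the $X_z$ are mutually independent. Consequently, for all $x,y\in\{0,\ldots,m\}$,
\begin{equation}\label{mass}
p_x:=\Pr[X=x]\geq(2\Delta)^{-m},\qquad q_y:=\Pr[Y=y]\geq(2\Delta)^{-m},
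\end{equation}
and $\Pr[X=x,\,Y=y]=p_xq_y$.

\smallskip
\emph{Step 2: each side can choose its question.} Let $P_x$ be the projection on $H_A$ corresponding to the event $X=x$. It acts only on vertices of depth at least $2T$. These are at distance at least $2T+1$ from the whole side of $v$. By Fact \ref{cone}, the unit vectors $\Psi$ and $p_x^{-1/2}(P_x\otimes1)\Psi$ have the same reduced state on $H_B$. By the uniqueness of purifications, there is a unitary $U_x$ on $H_A$ with
\[
(U_x\otimes1)\Psi=p_x^{-1/2}(P_x\otimes1)\Psi.
\]
Likewise, if $Q_y$ is the projection corresponding to $Y=y$, there is a unitary $W_y$ on $H_B$ with $(1\otimes W_y)\Psi=q_y^{-1/2}(1\otimes Q_y)\Psi$. Operators on different sides commute, so
\begin{equation}\label{steer}
(U_x\otimes W_y)\Psi=(p_xq_y)^{-1/2}(P_x\otimes Q_y)\Psi.
\end{equation}

\smallskip
\emph{Step 3: the strategy.} The players share $\Psi$. On question $x$, the first player applies $U_x$, performs the final measurement of $u$ and answers $a(u,v)$. On question $y$, the second applies $W_y$, performs the final measurement of $v$ and answers $b(v,u)$.

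By \eqref{steer}, their answers are distributed as $(a(u,v),b(v,u))$ conditioned on $X=x$ and $Y=y$. By Lemma \ref{far} and \eqref{E2}, these answers win whenever the labeling is good. So the probability of losing is at most $\epsilon/(p_xq_y)$, which is at most $C\epsilon$ by \eqref{mass}. Compressing the measurements to the supports of the two reduced states of $\Psi$ gives a strategy of dimension at most $d$ with the same error.
\end{proof}

\begin{thm}\label{transfer}
Let $\G$ be a game with at most $(\Delta-1)^T+1$ questions.
\begin{enumerate}
\item If $\err_d(\G)=0$ for some $d$, then $\Pi(\G)$ is exactly solvable in $T$ rounds.
\item If $\err(\G)=0$, then $\Pi(\G)$ is solvable in $T$ rounds.
\item If $\err(\G)>0$, then there is $\gamma>0$ such that, for all large $n$, every $T$-round algorithm succeeds with probability at most $e^{-\gamma n}$ on some instance of size $n$.
\end{enumerate}
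\end{thm}

\begin{proof}
Parts (1) and (2) follow from Proposition \ref{complete}, taking $\delta<1/(2n^2)$ for (2).

For (3), choose $\eta>0$ with $2\eta\leq1/(4\Delta)$ and $2C\eta<\err(\G)$, and choose an integer $L\geq N^2/\eta$. Take $\lfloor n/L\rfloor$ disjoint sets of $L$ identifiers from $\{1,\ldots,n\}$. By Proposition \ref{sound}, each set yields a choice of identifiers and ports on $\B$ for which the output is good with probability less than $1-\eta$.

Join these copies of $\B$ in a chain by edges between leaves, using each leaf at most once. Attach a path to another leaf to reach $n$ vertices, and give it the unused identifiers. Distinct cores are at distance greater than $2T$, so their outputs are mutually independent. The algorithm therefore succeeds with probability at most $(1-\eta)^{\lfloor n/L\rfloor}$.
\end{proof}

We can now prove the main theorem in its sharp form.

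\begin{cor}\label{main}
Fix $\Delta\geq3$ and $T\geq1$ with $(\Delta-1)^T+1\geq q_0$. The set of problems of degree $\Delta$ that are solvable in $T$ rounds is $\Pi^0_2$-complete. For every fixed $T\geq1$, the same holds for the set of all problems that are solvable in $T$ rounds.
\end{cor}

\begin{proof}
The map $\G\mapsto\Pi(\G)$ is computable. Hardness therefore follows from Fact \ref{games}(3) and Theorem \ref{transfer}.

For the upper bound, fix a problem, a size $n$ and a bound on the dimensions of all memories and messages. There are finitely many instances of size $n$. The failure probability on each is a polynomial in the real and imaginary parts of the entries of the channels and measurements. Hence the existence of an algorithm within the bound that fails with probability less than $1/n$ on each instance is a sentence about the real field. Such sentences are decidable by Tarski's theorem. Solvability says that for every $n$ some bound works, which is a $\Pi^0_2$ condition.
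\end{proof}

The next corollary shows that undecidability does not depend on the required success probability or on the availability of identifiers.

\begin{cor}\label{gap}
Fix $T\geq1$. There is a computable map $\M\mapsto\Pi_\M$ from Turing machines to problems such that:
\begin{itemize}
\item if $\M$ halts, then $\Pi_\M$ is exactly solvable in $T$ rounds;
\item if $\M$ does not halt, then the best worst-case success probability of a $T$-round algorithm for $\Pi_\M$ is exponentially small in $n$.
\end{itemize}
\end{cor}

\begin{proof}
Let $\Pi_\M=\Pi(\G_\M,\Delta,T)$, where $\Delta$ is the maximum of $3$ and the number of questions of $\G_\M$. Apply Fact \ref{games}(1) and Theorem \ref{transfer}.
\end{proof}

\section{A consequence for the size of messages}

The proof of Corollary \ref{main} shows that only the unbounded dimension prevents a finite search at a given $n$. Proposition \ref{sound} locates this dimension in the messages.

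\begin{thm}
Fix $T\geq1$.
\begin{enumerate}
\item There is no computable function $F$ such that every problem $\Pi$ that is exactly solvable in $T$ rounds is solvable in $T$ rounds with messages of at most $F(\Pi)$ qubits.
\item For every computable $f:\mathbb N\to\mathbb N$, there is a problem that is solvable in $T$ rounds and has the following property. For infinitely many $n$, every $T$-round algorithm that fails with probability less than $1/n$ on all instances of size $n$ uses messages of more than $f(n)$ qubits.
\end{enumerate}
\end{thm}

\begin{proof}
For any game $\G$, form $\Pi(\G)$ with $\Delta$ chosen as in Corollary \ref{gap}. Suppose that an algorithm with messages of $k$ qubits fails with probability less than $1/n$ on all instances of size $n$, where $n\geq4\Delta(1+N^2)$. Extend $\B$ to such an instance by attaching a path to a leaf. Proposition \ref{sound}, with $I=\{1,\ldots,n\}$, gives
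\begin{equation}\label{band}
\err_{4^{kT}}(\G)\leq\frac{C(1+N^2)}{n}.
\end{equation}
The numbers $C$ and $N$ are computable from $\G$. For given $\G$, $d$ and rational $t$, the inequality $\err_d(\G)\leq t$ is decidable by Tarski's theorem.

Suppose that $F$ is as in (1). Letting $n\to\infty$ in \eqref{band}, we see that $\M$ halts if and only if $\err_d(\G_\M)=0$ for $d=4^{TF(\Pi_\M)}$. This decides the halting problem, a contradiction.

Suppose that (2) fails for $f$. Then $\err(\G)=0$ if and only if \eqref{band} holds with $k=f(n)$ for all sufficiently large $n$. This is a $\Sigma^0_2$ condition on $\G$, contradicting Fact \ref{games}(2).
\end{proof}

\section{A general perspective on lower bounds}

We first prove the theorem on round elimination. It already fails at the step from one round to zero rounds.

\begin{thm}\label{nore}
There is no computable map $\Pi\mapsto\Pi'$ on problems such that $\Pi$ is solvable in one round if and only if $\Pi'$ is solvable in zero rounds. The same holds for exact solvability.
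\end{thm}

\begin{proof}
Take $T=1$ in Corollary \ref{gap}. For either notion, such a map would give that $\M$ halts if and only if $\Pi_\M'$ is solvable in zero rounds. The latter is decidable by Lemma \ref{zero}.
\end{proof}

\begin{remark}
One might hope to rescue round elimination by letting $\Pi'$ be a more general object, for example one with a continuum of labels. By Corollary \ref{main}, any computable replacement that characterizes solvability in one round must have a $\Pi^0_2$-hard zero-round test. Similarly, for solvability, the map in Theorem \ref{nore} does not exist even relative to an oracle for the halting problem.
\end{remark}

For proving lower bounds, only one direction of round elimination is needed. The next definition covers every mechanical method of this kind.

\begin{defn}
A \textbf{lower bound method} for $T$ rounds is a computably enumerable set of problems, none of which is exactly solvable in $T$ rounds.
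\end{defn}

For example, suppose that $\Pi\mapsto\Pi'$ is computable and that solvability of $\Pi$ in $t$ rounds implies solvability of $\Pi'$ in $t-1$ rounds, for all $t\geq1$. Then the problems whose $T$-th iterate is not solvable in zero rounds form a lower bound method. So do the problems for which a lower bound is provable in a given sound, computably axiomatized theory.

\begin{thm}
For every $T\geq1$ and every lower bound method $\mathcal L$ for $T$ rounds, there are infinitely many problems outside $\mathcal L$ for which all $T$-round algorithms have exponentially small worst-case success probability.
\end{thm}

\begin{proof}
Suppose that there are only finitely many. Adding them to $\mathcal L$ gives another lower bound method $\mathcal L'$. By Corollary \ref{gap}, we have $\Pi_\M\in\mathcal L'$ if and only if $\M$ does not halt. The non-halting machines would then be computably enumerable.
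\end{proof}

The same form of incompleteness argument is used by Goldbring and Hart \cite[Section 5]{GH} for embeddings of II$_1$ factors.

\section{An application to paths}

Finally, we consider locally checkable problems in the wider sense of \cite{NS}, restricted to paths. Each vertex now receives an input from a finite alphabet, on which its operations may depend. The problem specifies a length $r$ and lists the allowed combinations of inputs and outputs on subpaths of length $r$. In this setting, the gap of one round can be widened to a factor of two.

\begin{thm}\label{path}
Given $T\geq1$ and a Turing machine $\M$, one can compute a problem on paths that is solvable classically in $2T$ rounds and such that:
\begin{itemize}
\item if $\M$ halts, it is exactly solvable in $T$ quantum rounds;
\item if $\M$ does not halt, it is not solvable in $2T-1$ quantum rounds.
\end{itemize}
\end{thm}

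\begin{proof}
Write $\G_\M=(\mathsf Q,\mathsf A,V)$. The inputs are a blank symbol and the pairs $(1,x)$ and $(2,y)$ with $x,y\in\mathsf Q$. A vertex outputs an element of $\mathsf A$ at each port. Whenever vertices with inputs $(1,x)$ and $(2,y)$ are at distance $2T$, their outputs $a$ and $b$ at the ports facing each other must satisfy $V(x,y,a,b)=1$. In $2T$ rounds, both vertices learn $(x,y)$ and can output the first winning pair.

Suppose that $\G_\M$ has a strategy of error $0$, with state $\psi$. Every interior vertex prepares two copies of $\psi$. It sends the first half of one copy and the second half of the other through one port, and the remaining halves through the other port. These systems are forwarded until they have traveled distance $T$. At each port, a vertex with input $(1,x)$ measures the first half that arrives there, using $(E^x_a)_a$. A vertex with input $(2,y)$ measures the second half, using $(F^y_b)_b$. All other outputs are arbitrary. This solves the problem exactly.

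Conversely, suppose that an algorithm with $2T-1$ rounds fails with probability less than $1/n$, where $n>2T$. Run it on the path $0,1,\ldots,n-1$, with fixed identifiers, ports and orientation. Give $0$ the input $(1,x)$, give $2T$ the input $(2,y)$, and leave the other inputs blank.

View the execution as a circuit whose gates are the local operations. Let $\mathcal P_1$ and $\mathcal P_2$ be the sets of gates from which a directed path leads to the output of $0$ and of $2T$, respectively. No gate in $\mathcal P_1$ depends on $y$, and no gate in $\mathcal P_2$ depends on $x$. Both sets are closed under taking predecessors. Hence $\mathcal P_1\cap\mathcal P_2$ prepares a state that depends on neither input. The gates in $\mathcal P_1\setminus\mathcal P_2$ and in $\mathcal P_2\setminus\mathcal P_1$ act on disjoint parts of this state, and no wire runs between them.

After purifying the state, we obtain a strategy for $\G_\M$ of error less than $1/n$. Letting $n\to\infty$ gives $\err(\G_\M)=0$, so $\M$ halts.
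\end{proof}

\begin{cor}
Let $1\leq\alpha<2$ and $\kappa\geq0$. There is no algorithm that, given a problem on paths whose quantum round complexity $\tau$ is promised to be finite, returns an integer in $[\tau,\alpha\tau+\kappa]$.
\end{cor}

\begin{proof}
Choose $T$ with $\alpha T+\kappa<2T$. On the problems of Theorem \ref{path}, the answer would be less than $2T$ exactly when $\M$ halts.
\end{proof}

\end{document}
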